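\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[in]{fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheoremstyle{para}{9pt}{3pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{para}
\newtheorem{pp}[thm]{}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbb C}\newcommand{\bF}{\mathbb F}\newcommand{\bG}{\mathbb G}
\newcommand{\fp}{\mathfrak p}\newcommand{\fP}{\mathfrak P}\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}\newcommand{\fc}{\mathfrak c}
\newcommand{\fD}{\mathfrak D}\newcommand{\fM}{\mathfrak M}\newcommand{\fG}{\mathfrak G}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cJ}{\mathcal J}
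\newcommand{\cH}{\mathcal H}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}\newcommand{\cT}{\mathcal T}\newcommand{\cR}{\mathcal R}
\newcommand{\sG}{\mathscr G}\newcommand{\sX}{\mathscr X}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}\newcommand{\surj}{\twoheadrightarrow}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\red}{red}
\newcommand{\LT}{\mathrm{LT}}

\begin{document}

\title{The Manin constant over totally real fields}
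\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Manin ideal of a parametrization $\phi$ of an elliptic curve $E$ over a totally real field $F$ by a Shimura curve measures how far the pullback of a N\'eron differential is from being primitive. We prove the analogue of the Manin--Stevens conjecture: if $\phi$ remains optimal at all levels, then its Manin ideal is prime to every $p\ge 7$, however ramified in $F$, and is trivial when $F=\Q$. For general $F$ we also treat the primes above $2$, $3$, and $5$ that are semistable for $E$ or have local degree one, under a condition on $2$-torsion, and we show by an example over $\Q(\sqrt2)$ that the conjecture can fail at the remaining primes. In the absence of $q$-expansions, we use Heegner points: a prime factor of the Manin ideal would force their Euler system to satisfy a local condition that is too small for global duality.
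\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An elliptic curve $E$ over $\Q$ of conductor $N$ is a quotient of the Jacobians of $X_0(N)$ and $X_1(N)$. A N\'eron differential pulls back along such a quotient map $\phi$ to an integer multiple $c_\phi\cdot\omega_f$ of the differential of the normalized newform. Manin \cite{Man71} for $X_0(N)$ and Stevens \cite{Ste89} for $X_1(N)$ conjectured that $c_\phi=\pm1$ when $\phi$ is \emph{optimal}, that is, has connected kernel. After the partial results of \cite{Maz78}, \cite{Edi91}, \cite{AU96}, \cite{Ces18}, and \cite{CNS24}, both conjectures were recently proved by Chi, Liu, and Nie \cite{CLN26}.

\v Cesnavi\v cius, Neururer, and Saha showed that $\omega_f$ is a primitive differential on the N\'eron model of the Jacobian whenever the modular curve has rational singularities \cite[Theorem 5.15, Remark 5.16, Proposition 6.2]{CNS24}. Granting this, the conjecture no longer mentions $f$: it says that $\phi$ extends to a \emph{smooth} morphism of N\'eron models. In this form it makes sense for Shimura curves, which supply the modular parametrizations over totally real fields. There it predicts that the integrally normalized quaternionic newform, whose Petersson norm is studied over $\Q$ in \cite{Pra06} and \cite{Pas24}, is the pullback of a N\'eron differential. This is the question that we address.

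Let $F$ be a totally real field, let $B$ be a quaternion algebra over $F$ of discriminant $\fD$ that splits at exactly one real place, and let $\fM$ be an ideal prime to $\fD$. Let $U_1\subset U_0\subset\wh B^\times$ be the usual groups of level $\fM$, and write $J_U$ for the Jacobian of the Shimura curve of level $U$. For an elliptic curve $E$ over $F$ of conductor $\fD\fM$, a \emph{parametrization} is a surjection
\[
\phi\colon J_U\surj E\qquad\text{with}\quad U\subset U_0,
\]
some nonzero multiple of which factors through $J_{U_0}$. Its \emph{Manin ideal} $\fc_\phi\subset\cO_F$ is defined in terms of N\'eron models by
\[
\phi(\Lie\cJ_U)=\fc_\phi\cdot\Lie\cE ,
\]
and we define $\fc_\iota$ for an isogeny $\iota$ in the same way. We call $\phi$ \emph{stably optimal} if it remains optimal on $J_{U'}$ for every open $U'\subset U$. This is the normalization of Stevens: an optimal quotient of $J_1(N)$ is stably optimal, because every nontrivial congruence cover of $X_1(N)$ ramifies at a cusp. Every parametrization factors as
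\[
\phi=\iota\circ\phi^\sharp\qquad\text{with $\phi^\sharp$ stably optimal and $\iota\colon E^\sharp\to E$ an isogeny}
\]
(see Lemma \ref{sharp}), so the expected statement is that $\fc_\phi$ divides $\fc_\iota$. Over $\Q$ we prove it at all primes.

\begin{thm}[\S\ref{proofs}]\label{main-Q}
For $F=\Q$ and $U_1\subset U\subset U_0$, every parametrization
\[
\phi\colon J_U\surj E\qquad\text{satisfies}\qquad \fc_\phi\mid\fc_\iota .
\]
In particular, if $\phi$ is stably optimal, then $\fc_\phi=(1)$.
\end{thm}

\begin{thm}[\S\ref{proofs}]\label{main}
For a totally real field $F$, a prime $\fp\mid p$ of $F$, and a parametrization $\phi\colon J_U\surj E$ such that $U$ contains the $\fp$-component of $U_1$, we have
\[
\val_\fp(\fc_\phi)\le\val_\fp(\fc_\iota)
\]
in each of the following cases, where for $p=2$ and $F\ne\Q$ we also assume that $E^\sharp[2]\not\subset E^\sharp(F)$:
\begin{enumerate}[label={\upshape(\roman*)}]
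\item\label{i} $p\ge7$; or
\item\label{ii} $F_\fp=\Q_p$; or
\item\label{iii} $E$ is semistable at $\fp$, and either $p\nmid\deg(\iota)$, or $\#(\cO_F/\fp)>3$, or $\fp\mid\fD$.
\end{enumerate}
\end{thm}

We do not determine $\fc_\iota$ in general, but for optimal $\phi$ it only involves Eisenstein primes.

\begin{cor}[\S\ref{proofs}]\label{main-cor}
For an optimal parametrization $\phi\colon J_{U_0}\surj E$ and a $p$ for which $E[p]$ is absolutely irreducible, a prime $\fp\mid p$ can divide $\fc_\phi$ only if $p\le5$, $E$ is additive at $\fp$, and $F_\fp\neq\Q_p$.
\end{cor}

The last exception cannot be removed, so the literal analogue of Manin's conjecture is false.

\begin{thm}[\S\ref{sec-counter}]\label{counter}
For $F=\Q(\sqrt2)$, $\fD=(283)$, and $\fM=(2)$, the curve $E\colon y^2+2y=x^3+4x$ has absolutely irreducible $E[2]$ and is a quotient of $J_{U_0}$, yet $\sqrt2$ divides the Manin ideal of every parametrization $J_{U_0}\surj E$, and hence also that of the optimal quotient in its isogeny class.
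\end{thm}

Raynaud's exactness theorem, used as in \cite{Maz78} and \cite{AU96}, shows that $\fp\nmid\fc_\phi$ for optimal $\phi$ when $J_U$ is semistable at $\fp$ and the ramification index of $\fp$ is less than $p-1$. The methods that go further for modular curves rely on the cusps: \cite{Ces18} on multiplicity one for mod $p$ forms, \cite{CNS24} on Fourier expansions, and \cite{CLN26} on the unbounded denominators theorem \cite{CDT25}. We use no cusps and no bound on ramification. For $\fD=1$, Theorem \ref{main-Q} and \cite{CNS24} give a second proof that $c_\phi=\pm1$ for optimal quotients of $J_1(N)$.

Our core result is Theorem \ref{generate}. It says that, for stably optimal $\phi$ and suitable ring class characters $\chi$ of order prime to $p$, which cut out an extension $L_w$ of $F_\fp$,
\begin{equation}\label{star}\tag{$\star$}
\text{Heegner points generate the $\chi$-part of } E(L_w)\otimes\ov\bF_p .
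\end{equation}
Indeed, if they did not, global duality would produce two independent Selmer classes where Kolyvagin's argument \cite{Kol90} allows only one. Jetchev \cite{Jet08} used smaller local conditions in a similar way to detect Tamagawa numbers. On the other hand, if $\fp\mid\fc_\phi$, then \eqref{star} fails: at a semistable prime it fails for a character unramified at $\fp$, and at an additive prime above $p\ge7$ for a tamely ramified one, which sees the derivative of $\phi$ in the Serre--Tate coordinate.

The argument needs Heegner points to be nonzero modulo $p$. Cornut \cite{Cor02} deduced this for $X_0(N)$ from equidistribution and Ihara's theorem. Equidistribution is available in general \cite{CV05}, but the forms of Ihara's lemma in \cite{DT94} and \cite{MS21} restrict $p$ and $E[p]$. We only need the lemma at a density one set of primes, and in \S\ref{sec-ihara} we prove this much with no restrictions by adapting a method of Prasad and Rapinchuk \cite{PR16}.

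\begin{pp}[Notation and conventions]
For a prime $\fp\mid p$ of $F$, we let $\cO\subset F_\fp$ be the ring of integers, $\varpi$ a uniformizer, $\bF_q$ the residue field, and $\breve\cO\subset\breve F$ the completed maximal unramified extensions. We set $\bF:=\ov\bF_q$. For $\fp\nmid\fD$ we identify $B_\fp^\times$ with $\GL_2(F_\fp)$, set $n(b):=\mat1b01$, and let
\[
U_0(\fp^r)\supset U_1(\fp^r)\supset U(\fp^r)
\]
consist of the elements of $\GL_2(\cO)$ congruent modulo $\fp^r$ to $\mat**0*$, $\mat**01$, and $\mat1001$. For $i=0,1$, the group $U_i$ has $\fp$-component $U_i(\fp^{\val_\fp(\fM)})$ for $\fp\nmid\fD$ and is maximal at $\fp\mid\fD$. We write $\det$ for the reduced norm and $G$ for the norm one group of $B$. A hat on a field or an algebra denotes its finite ad\`eles, and $G_K$ is the absolute Galois group of a field $K$. Densities are Dirichlet densities.

We write $\wh E$ for the formal group of the N\'eron model $\cE_\cO$, also when evaluating it over ramified extensions. For a finite abelian group $A$ with an action of a group of order prime to $p$, a character $\chi$ \emph{occurs in} $A$ if $(A\otimes\bF)^\chi\ne0$. For a stable subgroup $A'$, it occurs in $A$ if and only if it occurs in $A'$ or in $A/A'$.
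\end{pp}

\section{Parametrizations and their levels}

A stably optimal parametrization need not be defined at level $U_0$. In this section we control the level that it needs at one prime, and we review the integral models that we use.

\begin{pp}[The tower of Shimura curves]\label{tower}
Let $X_U$ be the projective Shimura curve over $F$ whose complex points are $B^\times\backslash(\bC\smallsetminus\R)\times\wh B^\times/U$, plus cusps if $B=M_2(\Q)$. Its geometric components are indexed by $\wh F^\times/F^\times_+\det(U)$, and $G_F$ permutes them transitively by translations. The group $\wh B^\times$ acts on the right on the tower $X:=\varprojlim X_U$. The Jacobians $J_U:=\mathrm{Pic}^0_{X_U/F}$ form a tower under pushforward of divisors, and we set
\[
\cH:=\varinjlim H^1((X_U)_{\ov F},\bF_p)\qquad\text{and}\qquad\Pi:=\varinjlim\Hom_F(J_U,E).
\]
If $\Pi\neq0$, then $\Pi\otimes\bC$ is the irreducible representation of $\wh B^\times$ attached to $E$, and the center acts trivially on it (see \cite[\S3.2]{YZZ13} and \cite{Car86b}). The parametrizations are the nonzero elements $\phi$ of the rank one group $\Pi^{U_0}$. By the theory of newforms \cite{Cas73}, the Hecke operator $T_\fl$ acts on $\phi$ by the Frobenius trace $a_\fl$ of $E$, each Atkin--Lehner element acts by a sign, and
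\begin{equation}\label{Up}
\textstyle\sum_{b\in\cO/\fp}n(b/\varpi)\phi=0\qquad\text{if }\fp^2\mid\fM .
\end{equation}
If $\phi$ is stably optimal, then $\phi^*\colon H^1(E_{\ov F},\bF_p)\to\cH$ is injective for every $p$.
\end{pp}

\begin{lemma}\label{sharp}
Every parametrization is of the form $\phi=\iota\circ\phi^\sharp$ with $\phi^\sharp$ stably optimal and $\iota$ an isogeny. If $\phi$ is optimal at some level and $E[p]$ is absolutely irreducible, then $p\nmid\deg(\iota)$.
\end{lemma}

\begin{proof}
Let $\phi$ be defined at level $U$ and let $U'\subset U$ be open and normal. The number of components of the kernel of $\phi$ on $J_{U'}$ is the index of $\phi_*H_1(X_{U'}(\bC),\Z)$ in $H_1(E(\bC),\Z)$, and we need to bound it. Let $\Gamma\supset\Gamma'$ uniformize a component of $X_U$ and a component of $X_{U'}$ above it. The quotient of the images of their homology groups is an abelian quotient of $\Gamma/\Gamma'$. It has bounded order, because $\Gamma\cap G(F)$ has finite index in $\Gamma$ modulo the center and its closure in $G(\wh F)$ is a compact open subgroup, which has finite abelianization.

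The kernel of $H^1((X_U)_{\ov F},\bF_p)\to H^1((X_{U'})_{\ov F},\bF_p)$ embeds in $H^1(U/U',H^0((X_{U'})_{\ov F},\bF_p))$, on which $G_F$ acts through an abelian quotient. So it meets an absolutely irreducible submodule of dimension $2$ trivially, which gives the second claim.
\end{proof}

\begin{pp}[The translation homomorphism]\label{t}
Fix a parametrization $\phi$ and a prime $\fp$, and set $G_0:=U_0\cap G(F_\fp)$. An $h\in G_0$ fixes $\phi\in\Pi$ and preserves each geometric component, so the function $x\mapsto\phi(xh-x)$ is locally constant on $X_{\ov F}$. Call it $t(h)$. Then $t$ is a homomorphism with open kernel from $G_0$ to an abelian group. Since $t(h)$ is $G_F$-equivariant, it vanishes either everywhere or nowhere. After multiplying $\phi$ by an integer prime to $p$, we may assume that $t$ has $p$-power order.
\end{pp}

\begin{lemma}\label{level}
For a parametrization $\phi$ such that $t$ has $p$-power order,
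\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{la} if $H\subset U_0\cap B_\fp^\times$ is an open subgroup with $t(H\cap G_0)=0$, then $\phi$ is defined at level $H\times U^\fp$ for every sufficiently small $U^\fp$;
\item\label{lb} if $\fp\mid\fD$, then $t=0$;
\item\label{lc} if $\fp\nmid\fD$ and $q>3$, then $t(n(\cO))=0$;
\item\label{ld} if $\fp\nmid\fD$, $\fp^2\nmid\fM$, and $t(n(\cO))=0$, then $t=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{la} Let $\phi$ be defined at level $U=U_\fp\times U^\fp$ with $U_\fp$ normal in $H$. By Chevalley's theorem on units \cite{Che51}, for small $U^\fp$ every unit of $F$ that lies in $\det(U^\fp)$ also lies in $\det(U_\fp)$. The stabilizer in $H$ of a geometric component of $X_U$ is then $(H\cap G_0)U_\fp$. So a map from this component to $E$ that induces $\phi$ descends to $X_U/H$.

\ref{lb} The abelianization of $G_0$ has order $q+1$ by \cite{Rie70}.

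\ref{lc} There is an $a\in\cO^\times$ with $a^2-1\in\cO^\times$, so $n(\cO)$ consists of commutators in $G_0$.

\ref{ld} The Atkin--Lehner element acts on $\phi$ by a sign, so $t$ also kills the lower unipotent subgroup of $G_0$. The two unipotent subgroups generate a normal subgroup of index dividing $q-1$.
\end{proof}

\begin{pp}[Integral models]\label{models}
Let $U=U_\fp\times U^\fp$ with $U^\fp$ sufficiently small. We use the following facts.
\begin{enumerate}[label=(\alph*)]
\item\label{ma} If $\fp\mid\fD$ and $U_\fp$ is maximal, then $J_U$ has purely toric reduction at $\fp$, by the \v Cerednik--Drinfeld uniformization \cite{Var98}.
\item\label{mb} If $\fp\nmid\fD$ and $U_\fp=\GL_2(\cO)$, then $X_U$ has good reduction $\ov X$. Up to the action of the center, $T_\fp$ reduces to the sum of the Frobenius endomorphism $\Fr$ and its transpose. The curve of level $U_0(\fp)\times U^\fp$ has semistable reduction. If the central element $\varpi$ lies in $F^\times U$, then the supersingular points of $\ov X$ are $\bF_{q^2}$-rational, and this semistable reduction consists of two copies of $\ov X$, with each supersingular $s$ of the first glued to $\Fr(s)$ of the second. The two degeneracy maps restrict to these copies as $(\mathrm{id},\Fr)$ and $(\Fr,\mathrm{id})$.
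\end{enumerate}
For \ref{mb} and for the next paragraph, see \cite{Car86a} and \cite{Jar99}, or \cite{KM85} and \cite{Buz97} when $F=\Q$.
\end{pp}

\begin{pp}[Serre--Tate expansions]\label{ST}
For $\fp\nmid\fD$, the curves with good reduction carry a $\varpi$-divisible $\cO$-module $\sG$ of dimension $1$ and height $2$. We choose the sign conventions so that the $\fp$-part of the tower parametrizes bases of its Tate module. (The other convention changes the action by $g\mapsto g/\det(g)$, which does not affect our statements.) The curve of level $U=U_1(\fp^r)\times U^\fp$ has a smooth, nonproper $\cO$-model whose special fiber is the ordinary Igusa curve of trivializations of $\sG[\fp^r]^{\text{\'et}}$. By the irreducibility of Igusa curves, each geometric component of $X_U$ has connected special fiber in this model.

Let $\LT$ be the Lubin--Tate module over $\breve\cO$ and let $\nu$ be its $\cO^\times$-valued character of the inertia group. Call $x\in X(\ov F_\fp)$ \emph{canonical} if each $\tau$ in inertia sends $x$ to $x\mat{\nu(\tau)}001$. By Tate's theorem on $p$-divisible groups, $\sG_x$ is then $\LT\times F_\fp/\cO$, with the basis adapted to the two factors. So $x$ gives an $\breve\cO$-point of the model above. By Serre--Tate theory, the formal neighborhood of this point is $\mathrm{Ext}^1(F_\fp/\cO,\LT)\cong\LT$, and the elements $n(b/\varpi)$ with $b\in\cO/\fp$ act on it as the translations by the points of $\LT[\varpi]$.

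If $\phi$ is defined at level $U$, then the N\'eron property extends $y\mapsto y-x$ to a map from the component of $x$ in the smooth model to $(\cJ_U)_{\breve\cO}$. Hence $y\mapsto\phi(y-x)$ gives a map of formal schemes $\LT\to\wh E$, that is, a series $\Phi_x(T)\in T\breve\cO[[T]]$, and
\begin{equation}\label{derivative}
\text{if }\fp\mid\fc_\phi,\qquad\text{then}\qquad\Phi_x'(T)\equiv0\bmod\varpi .
\end{equation}
\end{pp}

\section{Ihara's lemma at almost all primes}\label{sec-ihara}

Ihara's lemma at $\fq$ is a statement about the $G(F_\fq)$-invariants of $\cH$. We show that a given class is invariant for very few $\fq$, and in Proposition \ref{ss} we translate this into a property of supersingular points.

\begin{thm}\label{ihara}
For a nonzero $x\in\cH$, the primes $\fq\nmid\fD$ such that $G(F_\fq)$ fixes $x$ have density $0$.
\end{thm}

\begin{pp}[Congruence extensions]\label{ext}
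Set $\bG:=G(\wh F)$, and write $\bG=\bG_S\times\bG^S$ for a set $S$ of finite primes. We use two known theorems.
\begin{enumerate}[label=(\arabic*)]
\item\label{MP} Every homomorphism from $G(F)$ to a finite group extends continuously to the compact group $\prod_{v\mid\fD}G(F_v)$ (the Margulis--Platonov conjecture for quaternion algebras, see \cite[Chapter 9]{PlR94}).
\item\label{meta} Every topological central extension of $\bG$ by $\R/\Z$ that splits over $G(F)$ is split. This is the main theorem of \cite{PR96}, which applies because $G$ is $\SL_2$ at a real place.
\end{enumerate}
By strong approximation, the group
\[
\cH^0:=\textstyle\varinjlim_W\Hom(G(F)\cap W,\bF_p),\qquad\text{with $W\subset\bG$ compact open,}
\]
is a smooth representation of $\bG$. By Chevalley's theorem, it contains the cohomology of the identity component of the tower $X_\bC$. For a subrepresentation $N\subset\cH^0$, complete $G(F)$ with respect to the finite intersections of kernels of homomorphisms that represent elements of $N$. This gives an extension
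\[
1\to C\to\wt\bG\to\bG\to1
\]
in which $G(F)$ is dense and $C$ is the compact Pontryagin dual of $N$.

Suppose that $S$ contains no divisor of $\fD$ and that $\bG_S$ acts trivially on $N$. Let $D_S$ be the closure of the commutator subgroup of the preimage of $\bG_S$. It is normal in $\wt\bG$ and surjects onto $\bG_S$. For $g$ above $\bG^S$, the map $h\mapsto[g,h]$ is a homomorphism from the preimage of $\bG_S$ to the abelian group $C$, so it kills $D_S$. Consequently,
\begin{equation}\label{central}
C\cap D_S\quad\text{is central in }\wt\bG .
\end{equation}
\end{pp}

\begin{proof}[Proof of Theorem \ref{ihara}]
Suppose that the set $S$ of such primes has upper density $\delta>0$. We shrink $S$ without changing $\delta$ so that its complement is infinite. Some $\wh B^\times$-translate of $x$ is nonzero on the identity component, so it generates a nonzero $N\subset\cH^0$ on which $\bG_S$ acts trivially.

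We first find a nonzero subrepresentation on which $G(F_v)$ acts trivially for \emph{all} $v\nmid\fD$. If $C\subset D_S$, then $N$ is one by \eqref{central}. Otherwise $\wt\bG':=\wt\bG/D_S$ is an extension of $\bG^S$ by a nonzero quotient $C'$ of $C$, and we show that $G(F_v)$ acts trivially on $C'$ for each $v\notin S$ prime to $\fD$.

Call a quadratic extension $K/F$ \emph{bad} if the primes of $S$ that split in it have upper density less than $\delta/4$. For $m$ bad fields, the Cauchy--Schwarz inequality for the sum of their quadratic characters over $S$ gives $(m\delta/2)^2\le\delta m$, so there are finitely many. If $K$ is not bad, then an abelian extension of $K$ in which the primes above $S$ split has degree at most $4/\delta$. Let $T$ be the norm one torus of $K$. By class field theory and the surjection $a\mapsto a/\ov a$ from $\wh K^\times$ to $T(\wh F)$, the closure of $T(F)$ in the prime-to-$S$ points of $T(\wh F)$ contains all $h$-th powers, where $h:=\lfloor4/\delta\rfloor!$.

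Fix a $c\in C'$, a regular semisimple $g\in G(F_v)$, and a prime $w\notin S\cup\{v\}$ that is unramified in all the bad fields. The map $\wt\bG'\to\bG^S$ is open and $G(F)$ is dense in $\wt\bG'$. So there are $t_i\in G(F)$ that converge to $c$, such that $F_w[t_i]$ is a ramified quadratic field and the centralizer $T_i$ of $t_i$ has a point $g_i\in T_i(F_v)$ with $g_i\to g$. Indeed, these are open conditions on the components at $w$ and $v$, and they can be met arbitrarily close to $1$. The field $F[t_i]$ is not bad, so $g_i^h$ lifts to the closure of $T_i(F)$ in $\wt\bG'$, and this lift commutes with $t_i$. Since $C'$ is compact, in the limit a lift of $g^h$ commutes with $c$. The elements $g^h$ generate $G(F_v)=\SL_2(F_v)$, so this group fixes $c$.

We may therefore start again with $S$ the set of all $v\nmid\fD$. Now $\bG^S$ is compact, so we may take $N$ to be finite and irreducible, and then $C\cap D_S$ is either $0$ or $C$. In the first case, $\wt\bG/D_S$ is a profinite extension of $\bG^S$ by $C$ in which $G(F)$ is dense, contrary to \S\ref{ext}~\ref{MP}. In the second case, $C$ is central by \eqref{central}, so by \S\ref{ext}~\ref{meta} a nontrivial character of $C$ extends to $\wt\bG$. This extension kills $D_S\supset C$, a contradiction.
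\end{proof}

The following is the abelian case of a principle that goes back to Ihara \cite{Iha75}.

\begin{prop}\label{ss}
For a prime $\fq\nmid p\fD$, a small level $U$ that is maximal at $\fq$ with $\varpi_\fq\in F^\times U$, a finite field $k\supset\bF_p$, and a $k$-torsor $\cT$ over a component of $\ov X$ over the quadratic extension of $\cO_F/\fq$, if all the supersingular points of this component have the same Frobenius element in $\cT$, then $G(F_\fq)$ fixes the class $x\in\cH\otimes k$ of $\cT$.
\end{prop}

\begin{proof}
After a constant twist, Frobenius acts trivially on the supersingular fibers of $\cT$. Extend $\cT$ trivially to the other components. By \S\ref{models}~\ref{mb}, the pullback of $\cT$ along the first degeneracy map and that of $\Fr^*\cT$ along the second restrict to the two copies of $\ov X$ as
\[
(\cT,\ \Fr^*\cT)\qquad\text{and}\qquad((\Fr^2)^*\cT,\ \Fr^*\cT).
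\]
The Frobenius isomorphism on the first copy and the identity on the second agree at the nodes, so the two pullbacks are isomorphic. By proper base change, their classes also agree on the generic fiber. Thus $x$ is fixed by the stabilizers of two adjacent vertices of the tree of $G(F_\fq)$, and these generate $G(F_\fq)$.
\end{proof}

\section{Nonvanishing of Heegner points modulo $p$}\label{sec-heegner}

We now construct the Heegner class and prove in Proposition \ref{nonzero} that it is nonzero. The method is that of Cornut \cite{Cor02}, combined with Vatsal's use of Galois conjugate characters \cite{Vat03}.

\begin{pp}[The setup]\label{setup}
Throughout \S\S\ref{sec-heegner}--\ref{sec-generate}, we fix a prime $\fp\mid p$, an embedding $\ov F\subset\ov F_\fp$, a parametrization $\phi$ defined at a small level $U$ that is normal in $U_0$, and an $\eps\in\{0,1\}$, with $\eps=0$ if $\fp\mid\fD$. We set
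\[
(n_\eps,\ \phi^\flat):=\begin{cases}(1,\ \phi)&\text{if }\eps=0,\\ \bigl(n(1/\varpi),\ \sum_{a\in\bF_q^\times}a^{-1}\,n(a/\varpi)\phi\bigr)&\text{if }\eps=1,\end{cases}
\]
where $\phi^\flat$ is viewed in $\Pi\otimes\bF_q$. With $V:=E[p]\otimes\bF$, so that $V^\vee=H^1(E_{\ov F},\bF)$, we assume that
\begin{equation}\label{inj}
(\phi^\flat)^*\colon V^\vee\to\cH\otimes\bF\quad\text{is injective.}
\end{equation}
\end{pp}

\begin{pp}[The field $K$]\label{K}
Consider the primes $P=(\alpha)$ for which $\alpha$ is totally negative, $F_v(\sqrt\alpha)$ is the unramified quadratic extension for $v\mid\fD$, and $\alpha$ is a square in $F_v$ for the other $v\mid2p\fM$. They have positive density. The image of \eqref{inj} lies in the $\bF$-span of a finite subspace of $\cH$, so, by Theorem \ref{ihara}, we may choose $P$ such that this image has no nonzero $G(F_P)$-invariants. We also require that $P\nmid 6p\fD\fM$, that $U$ be maximal at $P$, and that $F_P=\Q_\ell$ for a prime $\ell$. The CM extension $K:=F(\sqrt\alpha)$ embeds in $B$ and ramifies at no finite prime other than $P$. We let $\fP$ be its prime determined by $\ov F\subset\ov F_\fp$.
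\end{pp}

\begin{pp}[The CM points]\label{CM}
Let $z_0\in\bC\smallsetminus\R$ be a fixed point of $K^\times$. The \emph{CM points} $[z_0,g]\in X$ are defined over $K^{\mathrm{ab}}$, and we normalize class field theory so that $a\in\wh K^\times$ acts by $[z_0,g]\mapsto[z_0,ag]$. The splitting conditions give a $g_0$ with $g_0^{-1}\wh\cO_K^\times g_0\subset U_0$. We arrange that $g_0^{-1}\sqrt\alpha\,g_0=\mat01\alpha0$ at $P$. If $\fp\nmid\fD$, we also arrange that $g_0$ diagonalizes $K_\fp$, with $K_\fP$ in the first entry. We call a CM point $[z_0,g]$ \emph{admissible} if $g_\fp\in K_\fp^\times g_{0,\fp}$. This property is stable under $G_K$, and for $\fp\nmid\fD$ the admissible points are canonical in the sense of \S\ref{ST}. We will use the admissible points
\[
x_m:=\bigl[z_0,\ g_0\mat{\alpha^m}001_P\bigr]\qquad\text{for }m\gg0 .
\]
Set $Z:=\prod_{v\ne P}\cO_{K,v}^\times$, where for $\eps=1$ the factor at $\fp$ is replaced by $(\cO+\fp\cO_{K,\fp})^\times$, and set
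\[
\fG:=\wh K^\times/K^\times\wh F^\times Z,\qquad \Gamma_m:=\text{the image of }(\cO_{F,P}+P^m\cO_{K,P})^\times\text{ in }\fG .
\]
Since $K^\times/F^\times$ is discrete in $\wh K^\times/\wh F^\times$, for $m\geq1$ the group $(\cO_{F,P}+P^m\cO_{K,P})^\times/\cO_{F,P}^\times\simeq\Z_\ell$ maps isomorphically onto the open subgroup $\Gamma_m$. Thus $\fG=\fG_0\times\Gamma$ with $\fG_0$ finite, $\Gamma\simeq\Z_\ell$, and $\Gamma_m\subset\Gamma$ for large $m$. Let $\fG_1\subset\fG_0$ be the image of $\cO_{K,\fp}^\times$.

If $\gamma\in\Gal(K^{\mathrm{ab}}/K)$ acts trivially on the components of $X_U$, then
\[
y_\gamma:=\phi(\gamma x_mn_\eps-x_mn_\eps)\in E(K^{\mathrm{ab}})
\]
is defined. Since $\wh F^\times U_0$ fixes $\phi$, the Galois action on $y_\gamma$ factors through $\fG/\Gamma_m$.
\end{pp}

Following \cite{CV05}, we call an element of $\Gal(K^{\mathrm{ab}}/K)$ \emph{$P$-rational} if it comes from an $a\in\wh K^\times$ with $a_P\in K^\times F_P^\times$.

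\begin{lemma}\label{rational}
A $P$-rational element whose image in $\fG$ has finite order maps to $\fG_1$. The Frobenius elements at the split primes have infinite order in $\fG$. If $\eps=1$, then $\fG_1\cong\bF_q^\times$ is the inertia group at $\fP$, and otherwise $\fG_1$ is trivial.
\end{lemma}

\begin{proof}
Let $a\in\wh K^\times$ with $a_P=1$, and suppose that $a^j\in\beta\wh F^\times Z$ with $j\geq1$ and $\beta\in K^\times$. The component at $P$ shows that $\beta\in F^\times$, so $a^j\in\wh F^\times Z$. Each $v\ne P$ is unramified in $K$, so $K_v^\times/F_v^\times\cO_{K,v}^\times$ is torsion-free, and hence $a\in\wh F^\times\prod_{v\neq P}\cO_{K,v}^\times$. This gives the first two claims, and the case $j=1$ gives the last.
\end{proof}

\begin{pp}[The characters and the Heegner class]\label{chi}
Fix a character $\chi_0\colon\fG_0\to\bF^\times$ whose restriction to inertia at $\fP$ is $(\nu\bmod\fp)^\eps$. Fix a finite field $k\subset\bF$ that contains $\bF_q$, $\bF_{p^2}$, $\mu_\ell$, and the values of $\chi_0$, and let $\ell^r$ be the $\ell$-part of $\#k^\times$. Fix a faithful character $\psi\colon P^{-r}\cO_{F,P}/\cO_{F,P}\to k^\times$. The map $b\mapsto1+b\alpha^m\sqrt\alpha$ identifies its source with $\Gamma_{m-r}/\Gamma_m$, and this element acts on $x_m$ on the right by
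\begin{equation}\label{unip}
\mat1b{b\alpha^{2m+1}}1\in n(b)\GL_2(\cO_{F,P}).
\end{equation}
For large $m$, we let $\chi\colon\fG/\Gamma_m\to\bF^\times$ be a character that extends $\chi_0\times\psi$. It is faithful on $\Gamma/\Gamma_m$, and, by the choice of $r$, all such $\chi$ are conjugate over $k$. By Lemma \ref{rational}, the order of its value at a fixed Frobenius element at a split prime tends to infinity with $m$. It is trivial on the decomposition groups at the inert primes. We let $L/K$ be the cyclic extension cut out by $\chi$, whose degree is prime to $p$.

Set $\phi^\psi:=\sum_b\psi(b)^{-1}n(b)\phi^\flat\in\Pi\otimes k$, and fix a level $U'\subset U$ at which all the translates of $\phi$ in this sum are defined. Let $\Omega\subset\Gal(K^{\mathrm{ab}}/K)$ be the open subgroup that acts trivially on the components of $X_{U'}$. For $\gamma\in\Omega$, let
\[
\kappa_\gamma\in H^1(K,V\otimes\chi^{-1})=H^1(L,V)^\chi\quad\text{be the Kummer class of}\quad\textstyle\sum_{\sigma\in\fG/\Gamma_m}\chi(\sigma)^{-1}\sigma y_\gamma\in E(L)\otimes\bF .
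\]
For large $m$ there is a $\gamma_0\in\Omega$ with $\chi(\gamma_0)\ne1$, and we set $\kappa:=\kappa_{\gamma_0}$. Since $(\gamma_0-1)y_\gamma=(\gamma-1)y_{\gamma_0}$, every $\kappa_\gamma$ is a multiple of $\kappa$.
\end{pp}

\begin{thm}[Cornut--Vatsal, {\cite[Corollary 2.10 and \S3]{CV05}}]\label{CV}
Let $\fq\nmid\fD$ be inert in $K$ with $U'$ maximal at $\fq$, let $\red$ be the reduction of $X_{U'}$ at a place above $\fq$, and let $\cR\subset\Gal(K^{\mathrm{ab}}/K)$ be a finite set whose elements are distinct modulo the $P$-rational elements. For all large $m$ and all supersingular points $(s_\sigma)_{\sigma\in\cR}$ with $s_\sigma$ on the component of $\red(\sigma x_m)$, there is a $\gamma\in\Omega$ with $\red(\sigma\gamma x_m)=s_\sigma$ for every $\sigma\in\cR$.
\end{thm}

\begin{prop}\label{nonzero}
For all large $m$ and every $G_K$-stable subspace $V_1\subsetneq V$ that is defined over $k$, the image of $\kappa$ in $H^1(K,(V/V_1)\otimes\chi^{-1})$ is nonzero.
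\end{prop}

\begin{proof}
There are finitely many $V_1$, so we fix one, together with a nonzero $k$-rational $\xi\in V^\vee$ that kills it. We claim that $x:=(\phi^\psi)^*\xi\in\cH\otimes k$ is nonzero. Up to a unit, $x$ is the $\psi$-component of the nonzero $\GL_2(\cO_{F,P})$-invariant class $(\phi^\flat)^*\xi$. The diagonal torus permutes the faithful characters $\psi$ transitively, so if $x$ vanished, then $n(\alpha^{-1})$ would fix this class. Then so would $G(F_P)$, contrary to the choice of $P$.

Choose a prime $\fq$ whose Frobenius is a complex conjugation in the compositum of $K(E[p])$ and the totally real class field of $F$ with group $\wh F^\times/F^\times(\wh F^\times\cap U')$. Then $\fq$ is inert in $K$, its Frobenius $\Frob$ over $K$ acts trivially on $V\otimes\chi^{-1}$, and $\varpi_\fq\in F^\times U'$. By Theorem \ref{ihara}, we may also arrange that $G(F_\fq)$ fixes none of the nonzero classes in $\cH\otimes k$ obtained by restricting $x$ to a component of $X_{U'}$. For a point $y$ of $E$ over the residue field of $K$ at $\fq$, set
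\[
\rho(y):=\xi\bigl((\Frob-1)(\tfrac1py)\bigr)\in k,
\]
and extend $\rho$ linearly. On a component of the reduction with a supersingular base point $s_0$, the class $x$ is that of a combination of pullbacks of $[p]\colon E\to E$, and the Frobenius element of a supersingular point $s$ in this torsor is $\rho(\phi^\psi(s-s_0))$. By Proposition \ref{ss}, if $x$ is nonzero on the component, then this is nonzero for some $s$.

The field $K$ ramifies at $P$ and $F(E[p])$ does not, so $G_F=G_{F(E[p])}\,G_K$. Since $G_{F(E[p])}$ fixes $x$, there is a $\sigma_0\in G_K$, in a finite set independent of $m$, such that $x$ is nonzero on the component of $\sigma_0x_m$. Let $\cR\ni1$ be a set of lifts of the elements of $\fG_0/\fG_1$, and let $e:=\sum\chi(\sigma)^{-1}\sigma$, where the sum is over $\fG_0\times\Gamma_{m-r}/\Gamma_m$. The sum over $\fG_1$ turns $n_\eps\phi$ into $\phi^\flat$, and, by \eqref{unip}, the sum over $\Gamma_{m-r}/\Gamma_m$ turns this into $\phi^\psi$. Hence
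\[
\textstyle\sigma_0\,e\,y_\gamma=\sum_{\sigma\in\cR}\chi_0(\sigma)^{-1}\,\phi^\psi(\sigma_0\sigma\gamma x_m-\sigma_0\sigma x_m).
\]
By Lemma \ref{rational}, Theorem \ref{CV} applies to $\sigma_0\cR$. It gives a $\gamma$ for which the terms with $\sigma\ne1$ reduce to $0$ and $\rho$ is nonzero on the reduction of the term with $\sigma=1$.

The $k$-valued function $\sigma\mapsto\rho(\red(\sigma\,e\,y_\gamma))$ on $\fG/\Gamma_m$ is therefore nonzero. It transforms by $\chi_0\times\psi$ under a subgroup of $\ell$-power index, so it is a linear combination of the characters that extend $\chi_0\times\psi$. These are conjugate over $k$, so each of them has a nonzero coefficient. The coefficient of $\chi$ is a unit multiple of $\xi(\kappa_\gamma(\Frob))$. Thus $\kappa_\gamma$, and hence $\kappa$, is nonzero modulo $V_1$.
\end{proof}

\section{Heegner points generate the local points}\label{sec-generate}

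The goal of this section is to prove \eqref{star}. We keep the notation of \S\ref{sec-heegner} and let $L_w\subset\ov F_\fp$ be the completion of $L$. We let $\cD\subset E(\ov F_\fp)$ be the subgroup generated by the points
\[
\phi(x'n_\eps-xn_\eps)\qquad\text{for admissible CM points $x$, $x'$ on the same geometric component of $X_U$.}
\]

\begin{thm}\label{generate}
Assume \eqref{inj}, and for $p=2$ and $F\ne\Q$ assume that $E[2]\not\subset E(F)$. For all large $m$ and every open $\Gal(L_w/K_\fP)$-stable subgroup $A\subset E(L_w)$ that contains $\cD\cap E(L_w)$, the character $\chi$ does not occur in $E(L_w)/A$.
\end{thm}

\begin{pp}[Local conditions]\label{local}
Let $\cL$ be the local conditions on $V\otimes\chi^{\pm1}$ given by the Kummer images of the points of $E$ over the completions of $L$. They are dual to each other under the Weil pairing $\langle\ ,\ \rangle$. Let $\cF$ be the conditions on $V\otimes\chi^{-1}$ that agree with $\cL$ away from $\fP$ and for which $\cF_\fP$ is the image of $(A\otimes\bF)^\chi$. We need to show that $\cF_\fP=\cL_\fP$. Complex conjugation inverts $\chi$, so the $\cL$-Selmer groups of $V\otimes\chi$ and $V\otimes\chi^{-1}$ have the same dimension. Poitou--Tate duality \cite[Theorem 2.3.4]{MR04} then gives
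\begin{equation}\label{PT}
\dim\Sel_{\cF^\perp}(V\otimes\chi)=\dim\Sel_\cF(V\otimes\chi^{-1})+\dim(\cL_\fP/\cF_\fP).
\end{equation}
By construction, $\kappa\in\Sel_\cF(V\otimes\chi^{-1})$.

Fix a finite set $S$ of primes of $F$ that contains the divisors of $p\fD\fM$ and for which the $S$-class groups of $F$ and $K$ are trivial. Set
\[
M_0:=K\bigl(E[p],(\cO_{K,S}^\times)^{1/p}\bigr)\qquad\text{and}\qquad M:=LM_0 .
\]
The subgroup $\Gal(M/M_0)$ is central in $\Gal(M/K)$ and acts trivially on $V$. For large $m$, it contains an $h$ with $\chi(h)^2\ne1$. So the cohomology of $\Gal(M/K)$ with coefficients in any quotient of $V\otimes\chi^{-1}$ vanishes, and restriction to $G_M$ is injective on $H^1(K,-)$ for these quotients. We fix a complex conjugation $c\in G_F$.
\end{pp}

We recall Kolyvagin's construction \cite{Kol90} in a form that makes no assumption on $E[p]$ (compare with \cite{Nek07}).

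\begin{lemma}\label{koly}
For all but finitely many primes $\fl$ of $F$ that have a Frobenius element $\Frob_\fl\in c\,G_M$, there is a $\kappa_\fl\in H^1(K,V\otimes\chi^{-1})$ that satisfies $\cF$ away from $\fl$ and whose value at a generator $\tau$ of tame inertia at $\fl$ is
\[
\kappa_\fl(\tau)=c\cdot\kappa(\Frob_\fl^2).
\]
\end{lemma}

\begin{proof}
Such an $\fl$ is inert in $K$, and $p$ divides both $a_\fl$ and $N+1$, where $N$ is the norm of $\fl$. The $S$-units of $K$ are $p$-th powers modulo $\fl$. So a character of order $p$ of $(\cO_K/\fl)^\times$ extends to a character $\theta$ of $\wh K^\times/K^\times$ that is unramified away from $\fl$ and trivial on $K_v^\times$ for $v\in S$. It is trivial on $\wh F^\times$ because $p\mid N+1$. Let $L'/L$ be the extension of degree $p$ that it cuts out, and let $\sigma$ be the image of $\tau$ in its Galois group.

Let $y\in E(L)$ be the sum of the conjugates of $y_{\gamma_0}$ under $\Ker(\chi)\subset\fG/\Gamma_m$. Let $y'$ be the point defined like $y_{\gamma_0}$ with $x_m\mat{\varpi_\fl}001$ in place of $x_m$. The Galois action on $y'$ factors through an extension of $\fG/\Gamma_m$ by the group $I:=(\cO_K/\fl)^\times/(\cO_F/\fl)^\times$ of order $N+1$, which is its inertia subgroup at $\fl$. The $I$-orbit of $x_m\mat{\varpi_\fl}001$ is the divisor $T_\fl x_m$, so the $I$-conjugates of $y'$ sum to $a_\fl y_{\gamma_0}$. They all have the same reduction at any place above $\fl$, which is $\Fr(y_{\gamma_0})$ by \S\ref{models}~\ref{mb}. Therefore the sum $u\in E(L')$ of the conjugates of $y'$ under $\Ker(\chi)\cap\Ker(\theta)$ satisfies
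\[
\mathrm{Tr}_{L'/L}(u)=a_\fl\,y\qquad\text{and}\qquad u\equiv\tfrac{N+1}p\Fr(y)\ \text{ at every place above }\fl .
\]
The point $z:=u-\frac{a_\fl}py$ has trace zero, so $z':=\sum_{i=1}^{p-1}i\sigma^iz$ satisfies $(\sigma-1)z'=pz$. The formula
\[
d(g):=(g-1)(\tfrac1pz')-(1+\sigma+\dots+\sigma^{i-1})z\qquad\text{for }g|_{L'}=\sigma^i
\]
then defines a class $d\in H^1(L,E[p])$, and we let $\kappa_\fl$ be $\sum_{\sigma'\in\Gal(L/K)}\chi(\sigma')^{-1}\sigma'd$.

The places above $S$ split in $L'$, so there $d$ is the Kummer class of $z'$. The $G_K$-conjugates of $z'$ lie in $\cD\cap E(L_w)\subset A$, so $\kappa_\fl$ satisfies $\cF$ above $S$. At the other places away from $\fl$, the curve $E$ has good reduction and $L'/L$ is unramified, so $d$ dies in the local $H^1(-,E)$ by Lang's theorem. At $\fl$, inertia acts trivially on reductions, so the relation $\Fr^2-a_\fl\Fr+N=0$ gives
\[
d(\tau)\equiv-z\equiv\bigl(a_\fl-(N+1)\Fr\bigr)(\tfrac1py)=(\Fr-a_\fl)(\Fr^2-1)(\tfrac1py).
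\]
On $E[p]$ we have $\Fr-a_\fl=c$. The same computation applies to the conjugates of $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generate}]
Let $s\in\Sel_{\cF^\perp}(V\otimes\chi)$. On $G_M$ the classes $s$ and $\kappa$ are homomorphisms to $V$, and their complex conjugates are given by $s^c(g)=c\,s(cgc)$ and $\kappa^c(g)=c\,\kappa(cgc)$. For a $g\in G_M$, the Chebotarev theorem gives an $\fl$ as in Lemma \ref{koly} with $\Frob_\fl$ arbitrarily close to $cg$. The local pairings of $s$ and $\kappa_\fl$ sum to zero and vanish away from $\fl$, so $\langle s(\Frob_\fl^2),\kappa_\fl(\tau)\rangle=0$. Since $(cg)^2=(cgc)g$, this reads
\[
\langle\,c\,s^c(g)+s(g),\ \kappa^c(g)+c\,\kappa(g)\,\rangle=0\qquad\text{for all }g\in G_M .
\]
This is the vanishing of a quadratic form on the image of
\[
(\kappa,s^c,\kappa^c,s)\colon G_M\to(V\otimes\chi^{-1})^2\oplus(V\otimes\chi)^2 .
\]
A quadratic form that vanishes on an additive subgroup vanishes on its $\bF$-span. This span is stable under the element $h$ of \S\ref{local}, so it contains its projection $W$ to $(V\otimes\chi^{-1})^2$. We conclude that
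\begin{equation}\label{orth}
\langle w_1,w_2\rangle=0\qquad\text{for all $(w_1,w_2)$ in the span $W$ of }(\kappa,s^c)(G_M).
\end{equation}

Suppose first that $\kappa(G_M)$ spans $V$. If $(0,w)\in W$, then \eqref{orth} shows that $w$ is orthogonal to $V$, so $w=0$. Thus $W$ is the graph of an endomorphism of $V$ that preserves every line, that is, of a scalar. So $s^c$ is a multiple of $\kappa$ on $G_M$, and hence on $G_K$. The left side of \eqref{PT} is then at most $1$, and $\kappa\neq0$ gives $\cF_\fP=\cL_\fP$.

Otherwise, the span of $\kappa(G_M)$ is a $G_K$-stable $V_1\subsetneq V$ modulo which $\kappa$ vanishes. By Proposition \ref{nonzero}, it is a line $\bF v$ that is not defined over $k\supset\bF_{p^2}$. So $G_K$, and hence $G_F=G_{F(E[p])}G_K$, acts on $E[p]$ by scalars. By considering $c$, we get $p=2$ and $E[2]\subset E(F)$, so $F=\Q$. Write
\[
\kappa=s_0\otimes v\qquad\text{with}\qquad0\ne s_0\in H^1(K,\chi^{-1}),
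\]
and suppose that $\cF_\fP\ne\cL_\fP$. We claim that $s_0$ is locally trivial at all the primes above $2P\fD\fM$, except possibly at $\ov\fP$ when $2$ splits.
\begin{itemize}
\item At a divisor of $\fD$, the Tate uniformization shows that the Kummer image comes from the $\bF_2$-rational line $\mu_2\subset E[2]$, which does not contain $v$.
\item At $P$ and at the odd divisors of $\fM$, the character $\chi$ is locally nontrivial for large $m$, so the local $H^1$ vanishes.
\item At a split $\fP$, the space $\cL_\fP$ has dimension $[K_\fP:\Q_2]=1$ for large $m$, so $\cF_\fP=0$.
\end{itemize}
Elsewhere $s_0$ is unramified. So for any $v'\notin\bF v$, the class $s:=(s_0\otimes v')^c$ lies in $\Sel_{\cF^\perp}(V\otimes\chi)$: when $2$ splits, it satisfies $\cL$ away from $\fP$, and $\cF_\fP^\perp$ imposes no condition. This contradicts \eqref{orth}.
\end{proof}

\section{Smoothness of stably optimal parametrizations}

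We now show that a prime factor of the Manin ideal would contradict Theorem \ref{generate}. At additive primes we need $\eps=1$, and the following lemma, which verifies \eqref{inj} there, is the only place where we use that $p\ge7$.

\begin{lemma}\label{twist}
For $p\ge7$, a prime $\fp\mid p$ with $\fp^2\mid\fM$, and a parametrization $\phi$ for which $\phi^*\colon H^1(E_{\ov F},\bF_p)\to\cH$ is injective, \eqref{inj} holds with $\eps=1$.
\end{lemma}

\begin{proof}
The kernel of $(\phi^\flat)^*$ is stable under complex conjugation, whose eigenvalues are $1$ and $-1$, so it is defined over $\bF_p$. Suppose that it contains a nonzero $\bF_p$-rational $\xi$. Then $x:=\phi^*\xi\neq0$ is killed by all the conjugates $\sum_aa^{-p^i}n(a/\varpi)$. These generate the augmentation ideal of $\bF[\varpi^{-1}\cO/\cO]$, because they form a basis of it modulo its square. So $n(\varpi^{-1}\cO)$ fixes $x$.

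We have $\val_\fp(\fM)=2$. The translate $x':=\mat\varpi001x$ is fixed by $U(\fp)$, the diagonal matrices of $\GL_2(\cO)$, and $n(\cO)$, and the Atkin--Lehner element $\mat0110$ acts on it by a sign. So $\GL_2(\cO)$ fixes $x'$. Let $\pi_\fp$ be the local component of $\Pi\otimes\bC$. Since $\phi'\mapsto\phi'^*\xi$ is equivariant, the trivial representation of $\GL_2(\bF_q)$ is a constituent of the reduction modulo $p$ of $\Theta:=\pi_\fp^{U(\fp)}$. We show that this is impossible.

If $E$ is a ramified quadratic twist of a semistable curve over $F_\fp$, then the constituents of $\Theta$ are twists of the trivial or the Steinberg representation by the quadratic character. These stay irreducible and nontrivial modulo $p$. Otherwise, inertia acts on the prime-to-$p$ Tate modules of $E$ through a cyclic group of order $3$, $4$, or $6$. Then $\Theta|_{\SL_2(\bF_q)}$ is the Deligne--Lusztig representation $\pm R_T(\vartheta)$ for a torus $T$ of order $q\mp1$ and a character $\vartheta$ of order $2$ or $3$.

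Write $q=p^f$. By \cite[\S10.1]{Hum06}, the tensor product of the $f$ Frobenius twists of the indecomposable tilting module of highest weight $2p-2$ is a projective $\SL_2(\bF_q)$-module with a trivial quotient. Its Brauer character is
\[
\textstyle\mathrm{St}\cdot\prod_{i=0}^{f-1}\bigl(\zeta^{(p-1)p^i}+\zeta^{-(p-1)p^i}\bigr),
\]
where $\zeta^{\pm1}$ are the lifted eigenvalues. Since $\mathrm{St}\cdot\Theta$ is induced from $\vartheta$, a trivial constituent forces $\vartheta(\zeta)=\zeta^a$ for some $a=\sum_i\pm(p-1)p^i$. Such an $a$ satisfies $q+1-\frac{2q}p\le|a|\le q-1$. For $p\ge7$ this gives $0\le\#T-|a|<\frac13\#T$, so $\vartheta$ cannot have order $2$ or $3$.
\end{proof}

\begin{thm}\label{smooth}
In the setting of Theorem \ref{main}, some prime-to-$p$ multiple of $\phi^\sharp$ is defined at a level contained in $U$ at which its Manin ideal is prime to $\fp$.
\end{thm}

\begin{proof}
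We replace $(E,\phi)$ by $E^\sharp$ and a prime-to-$p$ multiple of $\phi^\sharp$ for which $t$ has $p$-power order. Thus \eqref{inj} holds with $\eps=0$. In each case below, we choose a level $U^\circ=H\times U^\fp$, with $U^\fp$ small, at which $\phi$ is defined, and we suppose that $\fp\mid\fc_\phi$ at this level. We write $J$ for $J_{U^\circ}$, apply Theorem \ref{generate} with any small normal level inside $U^\circ$, and let $\fm_w$ be the maximal ideal of $L_w$. Outside the second case, $U^\circ\subset U$.

\smallskip
\noindent\textbf{The case when $\fp\mid\fD$.} By Lemma \ref{level}, we may take $H$ to be maximal. By \S\ref{models}~\ref{ma}, over $\breve F$ the variety $J$ is uniformized by a split torus, and $\phi$ is induced by a character of this torus. The differential of this character vanishes modulo $\fp$, so the character is a $p$-th power, and $\phi(J(\breve F))\subset pE(\breve F)$. The CM points of $X_{U^\circ}$ are $\breve F$-rational, so $A:=E(K_\fP)\cap pE(\breve F)$ contains $\cD\cap E(K_\fP)$. Since $\fp$ is inert, $L_w=K_\fP$, and Theorem \ref{generate} gives $E(K_\fP)\subset pE(\breve F)$. This is false: the units $1+a\varpi$ of $K_\fP$ span a subspace of dimension at least $2$ in $\breve F^\times/\breve F^{\times p}$, and $E(\breve F)/p$ is the quotient of this group by the Tate parameter.

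\smallskip
\noindent\textbf{The case when $\fp\nmid\fD$, $\fp^2\nmid\fM$, and $t(n(\cO))=0$.} By Lemma \ref{level}, we may take $H$ to be the $\fp$-component of $U_0$, so that $J$ is semistable at $\fp$. Since $\fp\mid\fc_\phi$, the kernel of reduction in $J(\breve F)$ maps to $\wh E(\varpi^2\breve\cO)$. So
\[
Q:=\bigl(\phi(J(\breve F))+\wh E(\varpi^2\breve\cO)\bigr)/\wh E(\varpi^2\breve\cO)
\]
is a quotient of $\cJ(\bF)$, and, by semistability, it is a torsion group with $Q[p]$ finite. Take $\eps=0$ and $A:=E(L_w)\cap(\phi(J(\breve F))+\wh E(\varpi^2\breve\cO))$. For large $m$, the value of $\chi$ at the Frobenius of the split prime $\fP$ is not an eigenvalue on $Q[p]$, so $\chi$ does not occur in $A/\wh E(\fm_w^2)\subset Q$. It does occur in $\wh E(\fm_w)/\wh E(\fm_w^2)$, by the normal basis theorem. So it occurs in $E(L_w)/A$, contrary to Theorem \ref{generate}. Finally, $U^\circ\cap U$ has index dividing $q-1$ in $U^\circ$, so passing to this level does not change the valuation of $\fc_\phi$.

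\smallskip
\noindent\textbf{The case when $\fp^2\mid\fM$ and $p\ge7$.} By Lemma \ref{level}, we may take $H=U_1(\fp^r)$ with $r$ large. Take $\eps=1$, as Lemma \ref{twist} allows. For a nonzero $z\in\LT[\varpi]$, the field $\breve F(z)=\breve FL_w$ is tamely ramified with uniformizer $z$. By \eqref{derivative}, we have $\Phi_x(z)\equiv0\bmod z^2$ for every canonical $x$ and every such $z$. Each generator of $\cD$ is of the form
\[
\phi(x'-x)+\Phi_{x'}(z')-\Phi_x(z)\qquad\text{with }\phi(x'-x)\in E(\breve F)\text{ and }z,z'\in\LT[\varpi].
\]
So $\cD\cap E(L_w)$ lies in the group $A$ of those points of $E(L_w)$ that inertia fixes modulo $\wh E(\fm_w^2)$. The ramified character $\chi$ does not occur in $A/\wh E(\fm_w^2)$. It does occur in $\wh E(\fm_w)/\wh E(\fm_w^2)\cong\fm_w/\fm_w^2$, which is induced from the character $\nu\bmod\fp$ of inertia. This again contradicts Theorem \ref{generate}.

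\smallskip
\noindent\textbf{The case when $\fp^2\mid\fM$, $F_\fp=\Q_p$, and $t(n(\cO))=0$.} Take $H=U_1(\fp^r)$ with $r$ large, and identify $\LT$ with $\wh{\mathbb G}_m$. Since $E$ is additive, $[p]\equiv0\bmod p$ on $\wh E$. Hence $[p^j]\equiv0\bmod p^j$, and $\log_{\wh E}=\lim p^{-j}[p^j]$ has integral coefficients, as in Honda's theory \cite{Hon70}. For a canonical $x$, write
\[
\textstyle\log_{\wh E}\Phi_x(T)=\sum_{i=0}^{p-1}(1+T)^i\,f_i\bigl((1+T)^p-1\bigr)\qquad\text{with }f_i\in\breve\cO[[T]] .
\]
By \eqref{Up}, the sum of the translates of this series by $\LT[p]$ is constant, so $f_0$ is constant. By \eqref{derivative}, $f_i\equiv0\bmod p$ for $i\ne0$. Thus $\Phi_x\equiv0\bmod p$, so $y\mapsto\phi(y-x)$ vanishes on the whole connected Igusa curve through $x$. With $\eps=0$, the group $A:=\wh E(\fm_w)$ therefore contains $\cD\cap E(L_w)$. But $E(L_w)/A$ contains the additive group of the residue field of $L_w$, in which $\chi$ occurs, contrary to Theorem \ref{generate}.

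\smallskip
\noindent\textbf{The case when $\fp\nmid\fD$ and $t(n(\cO))\ne0$.} By Lemma \ref{level}~\ref{lc}, we have $q\le3$. Also $p\mid\deg(\iota)$, because $\deg(\iota)\,\phi^\sharp$ is defined at the level $U\supset n(\cO)$. So we are in case \ref{ii} of Theorem \ref{main}, that is, $F_\fp=\Q_p$. Let $j\ge1$ be minimal with $t(n(p^j\cO))=0$, set $g:=\mat{p^j}001$, and take $H=gU_1(\fp^r)g^{-1}$ with $r$ large. We apply \S\ref{ST} to $g^{-1}\phi$, which has the same Manin ideal. For a nonzero $z\in\LT[p]$, the point $\Phi_x(z)$ is a value of $t$ on $n(p^{j-1}\cO^\times)$, so it is a nonzero torsion point of $\wh E$. Its valuation is then at most $\frac1{p-1}=\val_p(z)$. So $\Phi_x'(0)$ is a unit, contrary to \eqref{derivative}.
\end{proof}

\begin{pp}[Proofs of Theorems \ref{main-Q} and \ref{main} and of Corollary \ref{main-cor}]\label{proofs}
At the level supplied by Theorem \ref{smooth}, the Manin ideal of $\phi=\iota\circ\phi^\sharp$ has valuation $\val_\fp(\fc_\iota)$. The map on Lie algebras at this level factors through $\Lie\cJ_U$, so at level $U$ the valuation can only be smaller. This is Theorem \ref{main}. Its case \ref{ii} gives Theorem \ref{main-Q}. In Corollary \ref{main-cor}, Lemma \ref{sharp} gives $p\nmid\deg(\iota)$, so $\fp\nmid\fc_\iota$ and $E^\sharp[p]\cong E[p]$, and Theorem \ref{main} applies. \qed
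\end{pp}

\section{A counterexample over $\Q(\sqrt2)$}\label{sec-counter}

We end by proving Theorem \ref{counter}. The reason for the failure is that $-1$ acts trivially on a Weierstrass model modulo $\varpi^2$, while the involution of the Shimura curve that induces it does not.

\begin{proof}[Proof of Theorem \ref{counter}]
Set $\varpi:=\sqrt2$ and $\fp:=(\varpi)$. The equation of $E$ has discriminant $-2^4\cdot283$. The reduction is multiplicative at the inert prime $283$, and Tate's algorithm gives type $\mathrm{IV}^*$ and conductor exponent $2$ at $\fp$. Since $E$ comes from $\Q$, it is modular, and so is a quotient of $J_{U_0}$. The cubic $x^3+4x+1$ has discriminant $-283$, so $G_F$ surjects onto $\GL_2(\bF_2)$. In particular, the optimal quotient is related to $E$ by an isogeny of odd degree.

Since $q=2$, the group $U_0(\fp^2)$ is conjugate to $U(\fp)$, so we work at the latter level. The group $\GL_2(\bF_2)\simeq S_3$ acts on the line spanned by a parametrization $\phi$, and it acts nontrivially because $E$ has bad reduction at $\fp$. So every transposition $s$ satisfies $s\phi=-\phi$.

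Let $\sX$ be the model over $\breve\cO$ defined by Drinfeld bases of $\sG[\varpi]$. For small level away from $\fp$ it is regular, with the completed local ring
\[
\breve\cO[[X,Y]]/\bigl(\varpi-\text{unit}\cdot XY(X+_\sG Y)\bigr)
\]
at each supersingular point \cite{Car86a}. The same holds at our level, because the covers of small level are \'etale. Indeed, a nontrivial stabilizer of a geometric point would come from a unit, not in $F$, of a CM extension of $F$ in which $283$ does not split. The totally positive units of $F$ are squares, so the only CM extensions with such units are $F(\sqrt{-1})$ and $F(\sqrt{-3})$, and $283$ splits in both.

Thus, in each connected component of $\sX$, the special fiber is the union of three reduced curves $Z$. Each $Z$, locally given by $X=0$, is fixed pointwise by the transposition $s\colon(X,Y)\mapsto(X,Y+_\sG X)$. Along the ordinary locus of $Z$, the function $X/\varpi$ is a unit, so
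\[
s\equiv\mathrm{id}+\varpi\,\partial\pmod{\varpi^2}\qquad\text{for a nonzero vector field $\partial$ on this locus.}
\]
Choose a base point that reduces to this locus. By the N\'eron property, $\phi$ gives a map $\wt\phi$ from the smooth open of $\sX$ with this special fiber to $\cE^0$, and $\wt\phi\circ s+\wt\phi$ is constant. The automorphism $-1\colon(x,y)\mapsto(x,-y-2)$ of $\cE^0$ is the identity modulo $2=\varpi^2$. So $\wt\phi\circ s-\wt\phi$ is constant modulo $\varpi^2$. For a N\'eron differential $\omega$, this means that
\[
\langle\phi^*\omega,\partial\rangle\quad\text{is a constant }b_Z\in\bF .
\]
The Hecke correspondences $T_\fl$ at the good primes are \'etale and commute with $s$. If $\fl$ splits in the abelian extension over which the geometric components are defined, then $T_\fl$ preserves $Z$, and so
\[
a_\fl\,b_Z=(\#(\cO_F/\fl)+1)\,b_Z=0 .
\]
The commutator subgroup of $G_F$ contains an element of order $3$ on $E[2]$, so some such $\fl$ has $a_\fl$ odd. Hence $b_Z=0$, and $\phi^*\omega$ vanishes on every $Z$. Since the special fiber is reduced, $\phi^*\omega$ is divisible by $\varpi$ as a section of the relative dualizing sheaf of $\sX$. Since $\sX$ is regular, these sections are the differentials on the N\'eron model of its Jacobian \cite[Proposition 6.2]{CNS24}, so $\fp\mid\fc_\phi$.
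\end{proof}

\end{document}
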